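\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\de}{\,\mathrm d}
\newcommand{\weak}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
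\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Degenerate solutions to sublinear equations]{Vanishing orders and singular set of degenerate solutions to sublinear equations without homogeneity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary solutions, with no minimality or non-degeneracy assumption, of
\[
-\Delta u=\lambda_+(u^+)^{p-1}-\lambda_-(u^-)^{q-1},
\]
where $1\le p<q<2$, $\lambda_+>0$, $\lambda_-\ge0$. We determine exactly which vanishing orders occur in the plane. For $\lambda_->0$ they are the exponents $\gamma_p=2/(2-p)$ and $\gamma_q=2/(2-q)$, the positive integers below $\gamma_p$, and the multiples of $1/2$ between $\gamma_p$ and $\gamma_q$. In dimension $n$ the largest order is still $\gamma_q$, the planar list holds outside a countably $(n-3)$-rectifiable set, and any other order is the degree of a homogeneous segregated harmonic configuration. We also prove that the singular set of every non-trivial solution is countably $(n-2)$-rectifiable. This includes the unstable obstacle problem.
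\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zero set of weak solutions $u\in H^1_\loc(\Omega)$ to
\begin{equation}\label{eq}
-\Delta u=\lambda_+(u^+)^{p-1}-\lambda_-(u^-)^{q-1},\qquad 1\le p<q<2,\quad \lambda_+>0,\quad\lambda_-\ge0,
\end{equation}
in a connected open set $\Omega\subset\R^n$, $n\ge2$. We read $(u^+)^0$ as $\chi_{\{u>0\}}$, so that $p=1$, $\lambda_-=0$ is the unstable obstacle problem. The \emph{singular set} is $S(u)=\{u=|\nabla u|=0\}$. The \emph{vanishing order} at a nodal point $x_0\in\{u=0\}$ is
\[
\cV(u,x_0)=\sup\big\{\beta>0:\ h(x_0,r)=O(r^\beta)\text{ as }r\to0^+\big\},\qquad h(x_0,r)^2:=r^{1-n}\int_{\pa B_r(x_0)}u^2 .
\]
The two phases have different scaling exponents, $\gamma_p=2/(2-p)<\gamma_q=2/(2-q)$. We call $x_0$ \emph{degenerate} if
\[
\liminf_{r\to0^+}r^{-\gamma_p}\sup_{B_r(x_0)}|u|=0 .
\]

For linear and superlinear equations, vanishing orders are integers and the singular set has dimension at most $n-2$ \cite{CF}. For sublinear equations with the sign of \eqref{eq}, unique continuation was established in \cite{SW,Ru,STe}. When $p=q$ and $\lambda_\pm>0$, Soave and Terracini \cite{STe} proved that there are no degenerate points, that each order is $\gamma_p$ or a smaller integer, and that $\dim_\cH S(u)\le n-2$.

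In \eqref{eq} degenerate points do occur, and the known theory largely stops at them. For the unstable obstacle problem, Monneau and Weiss \cite{MW} proved the dimension bound for solutions without degenerate points, and non-degenerate singularities were analyzed in \cite{ASW,ASW2}. Andersson and Weiss \cite{AW} constructed a degenerate solution, and asked whether the degenerate set can be large. For the general equation \eqref{eq}, Soave and Tortone \cite{STo} showed that local minimizers have no degenerate points. They deduced that the orders of local minimizers are $\gamma_p$ or smaller integers, and they proved the dimension bound for non-degenerate solutions. They also constructed degenerate solutions, whose vanishing orders and blow-ups they left as open problems. In the recent work \cite{FMP} on unstable problems from optimal control, degenerate points are handled by means of optimality conditions. Here we treat all solutions.

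\subsection*{Main results and organization of the paper}
Set $\gamma^*=\gamma_q$ if $\lambda_->0$, and $\gamma^*=+\infty$ if $\lambda_-=0$. For $k\in\N=\{1,2,\dots\}$ let
\[
\Gamma(k):=\begin{cases}
k&\text{if }k\le\gamma_p,\\
\gamma_p&\text{if }\gamma_p\le k\le2\gamma_p,\\
k/2&\text{if }2\gamma_p\le k\le2\gamma^*,\\
\gamma^*&\text{if }k\ge2\gamma^*,
\end{cases}
\qquad\qquad \cO:=\Gamma(\N).
\]
The set $\cO$ is finite if $\lambda_->0$. For the unstable obstacle problem, $\cO=\{1,2,\frac52,3,\frac72,\dots\}$. The blow-ups at degenerate points are described by the following class, in which
\[
T(v):=|\nabla v|^2I-2\nabla v\otimes\nabla v.
\]

\begin{definition}
For $b\ge0$, let $\cG_b$ be the set of non-negative $U\in H^1_\loc(\R^n)\setminus\{0\}$ such that
\begin{equation}\label{G}
-\Delta U\le bU^{q-1},\qquad \tfrac12\Delta(U^2)=|\nabla U|^2-bU^q,\qquad \dv\big(T(U)-\tfrac{2b}{q}U^qI\big)=0
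\end{equation}
in the sense of distributions. Let $\Lambda_n$ be the set of the positive degrees of homogeneous elements of $\cG_0$.
\end{definition}

Elements of $\cG_0$ are locally Lipschitz, and harmonic where positive (Lemma \ref{lem:lip}). They are thus segregated harmonic configurations of the kind studied in \cite{CL,TT}. The modulus of a harmonic polynomial is an example.

\begin{theorem}\label{thm:orders}
Let $u$ be a non-trivial solution of \eqref{eq}.
\begin{itemize}
\item[(i)] If $\lambda_->0$, then $\liminf_{r\to0^+}r^{-\gamma_q}h(x_0,r)>0$ at every nodal point. In particular, $\cV(u,x_0)\le\gamma_q$.
\item[(ii)] At every nodal point, $\cV(u,x_0)\in\cO\cup\big(\Lambda_n\cap(\gamma_p,\gamma^*)\big)$.
\item[(iii)] The set of nodal points where $\cV(u,x_0)\notin\cO$ is empty if $n=2$, at most countable if $n=3$, and countably $(n-3)$-rectifiable if $n\ge4$.
\end{itemize}
\end{theorem}

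Here a set is countably $d$-rectifiable if countably many Lipschitz images of $\R^d$ cover it up to an $\cH^d$-null set. No element can be removed from $\cO$, and in particular (i) is sharp.

\begin{theorem}\label{thm:ex}
For every $k\in\N$ there is a non-trivial solution of \eqref{eq} in $B_1\subset\R^2$ with $u(0)=0$ and $\cV(u,0)=\Gamma(k)$. Adding variables, each order in $\cO$ is attained on an $(n-2)$-dimensional set.
\end{theorem}

Theorem \ref{thm:orders} rests on the analysis of the rescalings
\[
v_r(x)=v_{x_0,r}(x):=\frac{u(x_0+rx)}{h(x_0,r)}.
\]
Their weak limits in $H^1_\loc(\R^n)$ along sequences $r\to0^+$ are called \emph{blow-ups}.

\begin{theorem}\label{thm:blow}
Let $u$ be a non-trivial solution of \eqref{eq}, $u(x_0)=0$ and $\gamma=\cV(u,x_0)$. Then $v_r$ is well defined and bounded in $H^1_\loc(\R^n)$ as $r\to0^+$, and every blow-up is non-trivial and $\gamma$-homogeneous.
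\begin{itemize}
\item[(i)] If $x_0$ is not degenerate, then $\gamma\le\gamma_p$. Each blow-up $v$ is a limit in $C^1_\loc$ and solves $-\Delta v=a(v^+)^{p-1}$ for some $a\ge0$, with $a=0$ if $\gamma<\gamma_p$.
\item[(ii)] If $x_0$ is degenerate, then $\gamma_p\le\gamma\le\gamma^*$ and every blow-up is non-positive. At least one blow-up is a strong limit in $H^1_\loc$ and has the form $-U$, with $U\in\cG_b$ for some $b\ge0$, and $b=0$ if $\gamma<\gamma^*$. If $n=2$ this holds for every blow-up, and when $b=0$ we have, in polar coordinates,
\[
U=c\,\rho^{k/2}\big|\sin\big(k(\theta-\theta_0)/2\big)\big|,\qquad k=2\gamma\in\N.
\]
\end{itemize}
\end{theorem}

Part (i) is essentially contained in \cite[Proposition 2.1 and Theorem 1.6]{STo}, and the new case is (ii). Our last result removes the non-degeneracy assumption from the dimension bounds of \cite{MW,STo}, and strengthens them to rectifiability. It answers the question of \cite{AW} recalled above.

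\begin{theorem}\label{thm:sing}
For every non-trivial solution of \eqref{eq}, the set $S(u)$ is countably $(n-2)$-rectifiable, and hence $\dim_\cH S(u)\le n-2$. If $n=2$, the degenerate points form a locally finite set, and every other point of $S(u)$ is isolated in $S(u)$.
\end{theorem}

We use the Weiss-type functionals of \cite{STe,STo}. We also use a frequency formula whose monotonicity comes from the sign of a Weiss energy, a mechanism found by V\u arv\u aruc\u a and Weiss \cite{VW} for water waves and developed by Kriventsov and Weiss \cite{KW} for the Bernoulli problem. Rectifiability is obtained from the discrete Reifenberg theorem of Naber and Valtorta \cite{NV}.

As in \cite{VW,KW}, the main difficulty is the strong convergence of $v_r$. At a degenerate point the coefficient $a(r)$ of the positive phase in the rescaled equation diverges, and energy might concentrate around many thin components of $\{v_r>0\}$. We show, in every dimension, that the energy lost in this way is at most $C\log a(r)$ times the potential energy of the positive phase. The monotonicity formulas give just enough integrability to make this product vanish along a sequence.

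\begin{remark}
Some questions are not settled here. For $n\ge3$ we do not know whether the exceptional set in Theorem \ref{thm:orders}-(iii) can be non-empty, and we have no explicit description of $\Lambda_n$; compare \cite[Section 5]{BD}. For $n=2$ we do not exclude that non-degenerate singular points accumulate at a degenerate one. We do not address uniqueness of blow-ups.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:pre} collects the differential identities. In Section \ref{sec:hom} we prove that solutions are asymptotically homogeneous at every nodal point. Section \ref{sec:comp} contains the compactness results, which are applied to blow-ups in Section \ref{sec:blow}. In Section \ref{sec:sing} we classify the two-dimensional blow-ups and complete the proofs of Theorems \ref{thm:orders}, \ref{thm:blow} and \ref{thm:sing}. Theorem \ref{thm:ex} is proved in Section \ref{sec:ex}.

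\section{Preliminaries}\label{sec:pre}

From now on $u$ is a non-trivial solution of \eqref{eq}, and $x_0$ is a nodal point, usually omitted from the notation. The symbol $\int_0$ denotes integration over a small interval $(0,r_0)$. Let $F_+(s)=\frac{\lambda_+}p(s^+)^p$ and $F_-(s)=\frac{\lambda_-}q(s^-)^q$. Since $u\in W^{2,s}_\loc$ for all $s<\infty$,
\begin{equation}\label{var}
\tfrac12\Delta(u^2)=|\nabla u|^2-pF_+(u)-qF_-(u),\qquad \dv\big(T(u)-2(F_++F_-)(u)I\big)=0 .
\end{equation}
When $h(r)>0$, the function $v_r$ solves \eqref{eq} with $\lambda_+,\lambda_-$ replaced by
\[
a(r):=\lambda_+\big(r^{\gamma_p}/h(r)\big)^{2-p},\qquad b(r):=\lambda_-\big(r^{\gamma_q}/h(r)\big)^{2-q}.
\]

\begin{remark}\label{rem:ell}
Consider solutions of \eqref{eq} whose coefficients converge to finite limits, and which are bounded in $L^2_\loc$. By elliptic estimates, a subsequence converges in $C^1_\loc$ and weakly in $W^{2,s}_\loc$. The limit $v$ solves the limit equation; for $p=1$ one uses that $\Delta v=0$ a.e.\ on $\{v=0\}$. Applied to $r^{-\gamma_p}u(x_0+r\,\cdot)$, this shows that $h(r)=o(r^{\gamma_p})$ implies $\sup_{B_r(x_0)}|u|=o(r^{\gamma_p})$.
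\end{remark}

\begin{proposition}[{\cite[Propositions 2.1 and 2.4]{STo}}]\label{prop:known}
The order $\cV=\cV(u,x_0)$ is finite. If $\cV<\gamma_p$, then $\cV\in\N$ and $u(x_0+x)=Y(x)+Z(x)$, where $Y\not\equiv0$ is a $\cV$-homogeneous harmonic polynomial and $|Z|+|x||\nabla Z|\le C|x|^{\cV+\delta}$ near $0$, for some $\delta>0$.
\end{proposition}

With all balls centered at $x_0$, define
\begin{gather*}
P(r)=r^{2-n}\int_{B_r}F_+(u),\qquad Q(r)=r^{2-n}\int_{B_r}F_-(u),\qquad R=(2-p)P+(2-q)Q,\\
D(r)=r^{2-n}\int_{B_r}|\nabla u|^2-2P-2Q,\qquad E_\gamma(r)=r^{1-n}\int_{\pa B_r}(r\pa_ru-\gamma u)^2,\\
W_\gamma(r)=r^{-2\gamma}(D-\gamma h^2),\qquad N(r)=D/h^2\quad(\text{if }h>0).
\end{gather*}
These are the functionals of \cite{STe,STo}, up to normalization. From \eqref{var} we get
\[
r(h^2)'=2r^{2-n}\int_{\pa B_r}u\,\pa_ru=2(D+R),\qquad rD'=2E_0-4(P+Q).
\]
Since $E_\gamma=E_0-2\gamma(D+R)+\gamma^2h^2$, it follows that
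\begin{align}
r(r^{-2\gamma}h^2)'&=2W_\gamma+2r^{-2\gamma}R,\qquad\qquad r(\log h)'=N+R/h^2,\label{dh}\\
r^{1+2\gamma}W_\gamma'&=2E_\gamma+2(2-p)(\gamma-\gamma_p)P+2(2-q)(\gamma-\gamma_q)Q,\label{dW}\\
rh^2N'&=2E_N+2(2-p)(N-\gamma_p)P+2(2-q)(N-\gamma_q)Q,\label{dN}
\end{align}
where $E_N(r)=E_{N(r)}(r)$. Moreover $R=r^{1-n}\int_{\pa B_r}u(r\pa_ru-Nu)$, so that
\begin{equation}\label{CS}
(R/h^2)^2\le E_N/h^2 .
\end{equation}
By H\"older's inequality, for $1\le\ell\le2$ and $\beta\ge0$,
\begin{equation}\label{hol}
h(\rho)\le M\rho^\beta\ \text{ for all }\rho\le r\quad\Longrightarrow\quad r^{2-n}\int_{B_r}|u|^\ell\le C(n)M^\ell r^{2+\ell\beta}.
\end{equation}

Suppose now that $\cV\ge\gamma_p$. We call $\kappa>\gamma_p$ \emph{admissible} if $Q=O(r^{2\kappa})$. By \eqref{hol}, every $\kappa$ in the non-empty interval $(\gamma_p,1+q\cV/2)$ is admissible. If $\lambda_-=0$, every $\kappa>\gamma_p$ is admissible.

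\begin{lemma}\label{lem:am}
Let $\kappa$ be admissible and $\gamma_p\le\gamma<\kappa$. Then $W_\gamma+Cr^{2(\kappa-\gamma)}$ is non-decreasing near $0$, so $W_\gamma(0^+)\in[-\infty,\infty)$ exists. If $W_\gamma(0^+)\ge0$, then
\[
D\ge\gamma h^2-Cr^{2\kappa},\qquad\text{and}\qquad r^{-2\gamma}h^2+Cr^{2(\kappa-\gamma)}\ \text{ is non-decreasing}.
\]
If $\lambda_-=0$, one can take $C=0$.
\end{lemma}

\begin{proof}
Integrate \eqref{dW}, and then \eqref{dh}.
\end{proof}

Let $\cD$ be the set of nodal points with $\cV\ge\gamma_p$ and $W_{\gamma_p}(0^+)\ge0$. It contains all points with $\cV>\gamma_p$, since there $h^2+P+Q=o(r^{2\gamma_p})$ by \eqref{hol}. At points of $\cD$, for every admissible $\kappa$,
\begin{equation}\label{star}
D\ge\gamma_ph^2-Cr^{2\kappa}.
\end{equation}

\section{Non-degeneracy and asymptotic homogeneity}\label{sec:hom}

The goal of this section is the following statement.

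\begin{proposition}\label{prop:hom}
At every nodal point, $h>0$ for small $r$, and:
\begin{itemize}
\item[(a)] $h(tr)/h(r)\to t^{\cV}$ as $r\to0^+$, locally uniformly in $t>0$; hence $\log h(r)/\log r\to\cV$;
\item[(b)] $r^{2-n}\int_{B_r}|\nabla u|^2+P+Q\le Ch^2$ for small $r$;
\item[(c)] $\int_0E_{\sigma(r)}(r)h(r)^{-2}\frac{\de r}r<\infty$ for some function $\sigma$ of bounded variation with $\sigma(0^+)=\cV$;
\item[(d)] $\cV\le\gamma^*$, $b(r)$ is bounded as $r\to0^+$, and $b(r)\to0$ if $\cV<\gamma^*$;
\item[(e)] if $x_0\notin\cD$, then $a(r)$ is bounded as $r\to0^+$. If $x_0\in\cD$, then
\[
a(r)\to\infty,\qquad \frac P{h^2}\to0,\qquad\liminf_{r\to0^+}\frac{P}{h^2}\log a=0.
\]
\end{itemize}
\end{proposition}

By (e) and Remark \ref{rem:ell}, $\cD$ is exactly the set of degenerate points. We need three lemmas.

\begin{lemma}\label{lem:freq}
Suppose that, near $0$, $h>0$, $N$ is bounded from below, and $rN'\ge E_N/h^2-Cr^\tau$ with $\tau>0$. Then {\rm(a)--(c)} hold with $\sigma=N$. Moreover $\int_0(R/h^2)^2\frac{\de r}r<\infty$ and $R/h^2\to0$.
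\end{lemma}

\begin{proof}
The function $N+Cr^\tau/\tau$ is monotone and bounded, and $\int_0E_Nh^{-2}\frac{\de r}r<\infty$. By \eqref{CS}, $R/h^2$ is square integrable for $\frac{\de r}{r}$, so $\int_r^{tr}Rh^{-2}\frac{\de\rho}\rho\to0$. Then \eqref{dh} gives (a) with exponent $N(0^+)$, which must therefore equal $\cV$. Since $r^{n-2}R$ is non-decreasing, (a) gives $R(r)/h(r)^2\le C\int_r^{2r}Rh^{-2}\frac{\de\rho}\rho\to0$. Finally, (b) follows because $N$ is bounded.
\end{proof}

\begin{lemma}\label{lem:neg}
If $\lambda_->0$, then $W_{\gamma_q}(0^+)<0$ and $\cV\le\gamma_q$.
\end{lemma}

\begin{proof}
By \eqref{dW}, $W_{\gamma_q}$ is non-decreasing. Suppose that $W_{\gamma_q}\ge0$. Then $r^{-\gamma_q}h$ is non-decreasing, and it is positive because $\cV<\infty$. Hence $a(r),b(r)\ge c>0$ for small $r$. Also $N\ge\gamma_q$, so Lemma \ref{lem:freq} applies by \eqref{dN}. Thus $v_r$ is bounded in $H^1(B_1)$, and
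\[
\int_{B_1}(v_r^+)^p+(v_r^-)^q\le CR/h^2\to0 .
\]
By compactness of the trace, this contradicts $\|v_r\|_{L^2(\pa B_1)}=1$. So $W_{\gamma_q}(0^+)<0$.

If $\cV>\gamma_q$, then $x_0\in\cD$ and some $\kappa>\gamma_q$ is admissible. Then \eqref{star} gives $W_{\gamma_q}(0^+)\ge0$, which we have just excluded.
\end{proof}

\begin{lemma}\label{lem:decay}
Set $\eps_p=1$ and $\eps_q=\gamma_q-\gamma_p$. Let $\ell\in\{p,q\}$, $\gamma=\gamma_\ell$, $0<\eps\le\eps_\ell$ and $\beta=\gamma-\eps$. Suppose that $h=O(r^\beta)$ and $\liminf_{r\to0^+}W_\beta\ge0$. If $B_r(x_0)\Subset\Omega$ and $m=r^{-\gamma}h(r)$, then
\begin{gather}
h(tr)\le Ct^\beta\big(h(r)+\eps^{-\gamma}r^\gamma\big)\quad\text{for }0<t\le1,\label{dec}\\
-W_\gamma(r)\le\eps m^2+C\eps^{-1}(m+\eps^{-\gamma})^\ell .\label{Wlow}
\end{gather}
Here $C$ depends only on $n,p,q,\lambda_\pm$ and on a bound for $|u|$ in $B_r(x_0)$.
\end{lemma}

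\begin{proof}
Let $M=\sup_{\rho\le r}\rho^{-\beta}h(\rho)$. If $\ell=q$, the coefficient of $P$ in the formula \eqref{dW} for $W_\beta'$ is non-negative. If $\ell=p$, we have $|u|^q\le C|u|^p$. In both cases \eqref{hol} gives $W_\beta'(\rho)\ge-CM^\ell\rho^{(2-\ell)\eps-1}$ for $\rho\le r$. We integrate from $0$ to $\rho$, and then integrate \eqref{dh} from $\rho$ to $r$:
\[
W_\beta(\rho)\ge-C\eps^{-1}M^\ell\rho^{(2-\ell)\eps},\qquad M^2\le r^{-2\beta}h(r)^2+C\eps^{-2}M^\ell r^{(2-\ell)\eps}.
\]
For $\tilde M=r^{-\eps}M$, the second inequality reads $\tilde M^2\le m^2+C\eps^{-2}\tilde M^\ell$. So $\tilde M\le C(m+\eps^{-\gamma})$, which is \eqref{dec}. The first inequality now gives \eqref{Wlow}, since $-W_\gamma=\eps m^2-r^{-2\eps}W_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
We have $\cV\le\gamma^*$ by Lemma \ref{lem:neg}. When $\cV<\gamma^*$, (d) follows from (a). There are three cases.

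\smallskip
\emph{Case 1: $\cV<\gamma_p$.} All the claims follow from Proposition \ref{prop:known}, with $\sigma\equiv\cV$.

\smallskip
\emph{Case 2: $x_0\in\cD$ and $\cV<\gamma^*$.} There is an admissible $\kappa>\cV$. Fix $\gamma\in(\cV,\kappa)$. Since $h$ is not $O(r^\gamma)$, Lemma \ref{lem:am} gives $W_\gamma(0^+)<0$. Together with \eqref{star}, this yields
\[
\gamma_ph^2-Cr^{2\kappa}\le D\le\gamma h^2-cr^{2\gamma}
\]
for small $r$. Hence $h\ge cr^\gamma$. With $\tau=2(\kappa-\gamma)$, we get $Q\le Cr^\tau h^2$ and $\gamma_p-Cr^\tau\le N\le\gamma$. By \eqref{CS} and Young's inequality, $Cr^\tau P/h^2\le E_N/h^2+C'r^{2\tau}$. So \eqref{dN} implies
\[
rN'\ge\frac{E_N}{h^2}+2(2-p)|N-\gamma_p|\frac P{h^2}-Cr^\tau .
\]
Lemma \ref{lem:freq} applies, and in addition $\int_0|N-\gamma_p|Ph^{-2}\frac{\de r}r<\infty$.

By Lemma \ref{lem:am}, $r^{-\gamma_p}h$ has a finite limit. Suppose it is positive. By Remark \ref{rem:ell}, a sequence $v_{r_j}$ converges in $C^1_\loc$ to a solution of $-\Delta v=a_0(v^+)^{p-1}$ with $a_0>0$, $v(0)=0$ and $\|v\|_{L^2(\pa B_1)}=1$. Since $P/h^2\to0$, this $v$ is non-positive and harmonic in $B_1$, against the maximum principle. Thus $a(r)\to\infty$.

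By \eqref{dh}, $r(\log a)'=-(2-p)(N-\gamma_p+R/h^2)$. The integral bounds obtained above therefore give
\[
\int_0\frac{P}{h^2}\,|(\log a)'|\de r<\infty .
\]
If $Ph^{-2}\log a\ge c>0$ near $0$, then $\log\log a$ would be bounded. This proves (e).

\smallskip
\emph{Case 3: the remaining points.} Either $\cV=\gamma_p$ and $x_0\notin\cD$, or $\cV=\gamma_q$ and $\lambda_->0$. Let $\ell=p$ or $\ell=q$ respectively, and $\gamma=\gamma_\ell=\cV$. Then $W_\gamma(0^+)<0$, by the definition of $\cD$ or by Lemma \ref{lem:neg}.

Lemma \ref{lem:decay} applies for every $\eps\le\eps_\ell$. Indeed, $\liminf W_\beta\ge0$ follows from \eqref{hol} if $\ell=p$, and from \eqref{star} with $\kappa\in(\beta,\gamma_q)$ if $\ell=q$. Let $m(r)=r^{-\gamma}h(r)$. We choose $\eps=\eps_\ell(1+m)^{-1/\gamma}$ in \eqref{Wlow}. Since $\ell=2-2/\gamma$,
\begin{equation}\label{subq}
-W_\gamma\le C(1+m)^{2-1/\gamma}.
\end{equation}
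Put $\omega=-W_\gamma$ if $\ell=q$. If $\ell=p$, put $\omega=-W_\gamma-Cr^{2(\kappa-\gamma)}$, with $\kappa$ admissible and $C$ large. Near $0$ we have $0<c\le\omega\le-W_\gamma$ and, by \eqref{dW},
\begin{equation}\label{dom}
-r\omega'\ge2r^{-2\gamma}E_\gamma,\qquad\text{and also}\quad-r\omega'\ge cr^{-2\gamma}P\ \text{ if }\ell=q .
\end{equation}
Since $m$ is the $L^2(\pa B_1)$ norm of $r^{-\gamma}u(x_0+r\,\cdot)$, we also have
\begin{equation}\label{dm}
(rm')^2\le r^{-2\gamma}E_\gamma .
\end{equation}

We claim that $m\ge c>0$ near $0$. Suppose that $m(r_j)\to0$ with $r_j\to0$. By \eqref{subq} the monotone function $\omega$ is bounded. So \eqref{dom} and \eqref{dm} give $m(tr_j)\to0$ for each $t>0$. By \eqref{dec} and dominated convergence, $\int_{B_{r_j}}u^2=o(r_j^{n+2\gamma})$. H\"older's inequality gives $Q(r_j)=o(r_j^{2\gamma})$, and the same for $P$ if $\ell=p$. If $\ell=q$, then $P=o(r^{2\gamma})$ follows from \eqref{dom}, because $r^{n-2}P$ is non-decreasing. Therefore $\liminf_j W_\gamma(r_j)\ge0$, a contradiction.

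The claim gives (d) if $\ell=q$, and (e) if $\ell=p$. It also turns \eqref{subq} into $m^2\ge c\,\omega^s$, with $s=2\gamma/(2\gamma-1)>1$. Hence
\[
\int_0\frac{-\omega'}{m^2}\de r\le C\int_0\frac{-\omega'}{\omega^s}\de r<\infty .
\]
By \eqref{dom} we obtain (c) with $\sigma\equiv\gamma$, and then (a) by \eqref{dm}. If $\ell=q$, we also obtain $\int_0Ph^{-2}\frac{\de r}r<\infty$. As in Lemma \ref{lem:freq}, this implies $P/h^2\to0$. It implies the rest of (e) as well, because $\log a$ is comparable to $|\log r|$ by (a).

Finally, \eqref{dec}, \eqref{hol} and the claim give $Q\le Cr^2h^q\le Ch^2$, and likewise $P\le Ch^2$ if $\ell=p$. Since $D\le\gamma h^2$, (b) follows.
\end{proof}

We record two consequences. By (a) and (b), for all $t>0$,
\begin{equation}\label{energy}
\limsup_{r\to0^+}\int_{B_t}|\nabla v_r|^2\le Ct^{n-2+2\cV}.
\end{equation}
Moreover, for fixed $0<s<t$ and small $r$,
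\begin{equation}\label{radial}
\int_{B_t\setminus B_s}|x\cdot\nabla v_r-\sigma(r)v_r|^2\le C\int_{sr}^{tr}\frac{E_{\sigma(\rho)}(\rho)}{h(\rho)^2}\frac{\de\rho}\rho+C\Big(\osc_{[sr,tr]\cup\{r\}}\sigma\Big)^2 .
\end{equation}
By (c), the right hand side tends to $0$, and it is integrable near $0$ for $\frac{\de r}r$.

\section{Compactness of almost stationary superharmonic functions}\label{sec:comp}

Up to Corollary \ref{cor:comp} we assume $n\ge3$. Functions of two variables are covered by adding a third one. We consider functions on $B_1$ such that
\begin{equation}\label{H}
-\Delta v=\mu+g,\qquad\mu\ge0\ \text{ a Radon measure},\qquad\|v\|_{H^1(B_1)}+\|g\|_{L^2(B_1)}\le K .
\end{equation}
Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$. Constants may depend on $n$, $K$ and $\eta$. Let $G$ be the fundamental solution of $-\Delta$, and set $\nu=\eta\mu$ and $w=G*\nu$. Then $\nu(\R^n)\le C$ and $w=\eta v+G*(2\nabla\eta\cdot\nabla v+v\Delta\eta-\eta g)$. Hence
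\begin{equation}\label{zeta}
\nabla w=\eta\nabla v+\zeta,\qquad\|\zeta\|_{H^1(B_2)}\le C,\qquad|\zeta(x)|\le C|x|^{1-n}\ \text{ for }|x|\ge2 .
\end{equation}
In particular the fields $\zeta$ lie in a compact subset of $L^2(\R^n)$, and $\nu$ has finite energy $\iint G(x-y)\de\nu\de\nu=\int|\nabla w|^2$.

For any compactly supported measure $\nu\ge0$ of finite energy, and any $C^1$ vector field $X$ with bounded derivative,
\begin{equation}\label{sym}
\int_{\R^n}T(G*\nu):DX=\frac1{|\pa B_1|}\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^n}\de\nu(x)\de\nu(y).
\end{equation}
Indeed, for smooth $\nu$ the left hand side equals $-2\int X\cdot\nabla(G*\nu)\de\nu$, and one symmetrizes in $x,y$. The general case follows by radial mollification and dominated convergence: the mollified kernels are bounded by $CG(x-y)$, and the diagonal is $\nu\otimes\nu$-null. This symmetrization, and the planar form of the next lemma, go back to the theory of vortex sheets \cite{De,EM}.

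\begin{lemma}\label{lem:defect}
Let $v_j$ satisfy \eqref{H}, with $v_j\weak v$ in $H^1(B_1)$ and $\nabla(v_j-v)\otimes\nabla(v_j-v)\weak\cM$ as measures. Then $2\cM\le(\tr\cM)I$. In particular, $\cM$ vanishes on any set where its density with respect to $\tr\cM$ has rank at most one.
\end{lemma}

\begin{proof}
Up to a subsequence, $g_j\weak g$, $\nu_j\weak\nu$, and $\zeta_j\to\zeta$ in $L^2$. For a unit vector $e$, \eqref{zeta} gives
\[
\int\eta^2\de(\tr\cM-2\cM e\cdot e)=\lim_j\int\big(T(w_j)-T(w)\big):e\otimes e .
\]
Apply \eqref{sym} with $X=(x\cdot e)e$. The kernel, set equal to $0$ on the diagonal, is non-negative and lower semi-continuous. So the limit is non-negative.
\end{proof}

To exclude defects of higher rank, we test \eqref{sym} with the gradient of a convex function adapted to $\nu$. This is inspired by Serre's use of optimal transport potentials for positive divergence-free tensors \cite{Se}. Here we also need an upper bound on the Hessian.

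\begin{lemma}\label{lem:convex}
Let $z_1,\dots,z_J\in\R^d$, $\delta>0$ and $L=2J^{1/d}\delta$. There is an $L$-Lipschitz function $\psi$ on $\R^d$ with $0\le D^2\psi\le I$ and $\int_{B_\delta(z_i)}\Delta\psi\ge c(d)\delta^d$ for every $i$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of convex $L$-Lipschitz functions such that $\psi(x+y)+\psi(x-y)-2\psi(x)\le|y|^2$ for all $x,y$. Denoting by $\psi^*$ the Legendre transform, we minimize on $\mathcal K$
\[
\mathcal J(\psi)=\frac1J\sum_i\psi(z_i)+\frac1{|B_L|}\int_{B_L}\psi^* .
\]
This functional is non-negative and unchanged by adding constants. It is finite at $\psi(x)=\max_{|\xi|\le L}(x\cdot\xi-|\xi|^2/2)$. So a minimizer $\psi$ exists, by the Arzel\`a--Ascoli theorem and Fatou's lemma.

Fix $z=z_i$ and let $l$ be the affine function tangent to $\psi$ at $z$. We claim that $\psi-l>\delta^2/4$ somewhere on $\pa B_\delta(z)$. Suppose not, and let $\pi=l+\frac12|x-z|^2-\delta^2/4$. The function $\pi-\psi$ is convex, has minimum $-\delta^2/4$ at $z$, and is non-negative on $\pa B_\delta(z)$. So it is non-negative outside $B_\delta(z)$.

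Let $\tilde\psi$ be the convex envelope of $\min\{\psi,\pi\}$. Then $\psi-\delta^2/4\le\tilde\psi\le\psi$, with equality on the left at $z$. The bound on second differences passes to minima and to convex envelopes, so $\tilde\psi\in\mathcal K$. Moreover $\tilde\psi^*=\max\{\psi^*,\pi^*\}\le\psi^*+\delta^2/4$. If $\pi^*(\xi)>\psi^*(\xi)$, then $\pi<\psi$ at the point $z+\xi-\nabla\psi(z)$, where $\pi^*(\xi)$ is attained. This forces $\xi\in B_\delta(\nabla\psi(z))$. Thus
\[
\mathcal J(\tilde\psi)-\mathcal J(\psi)\le\frac{\delta^2}4\Big(-\frac1J+\frac{\delta^d}{L^d}\Big)<0 ,
\]
and the claim follows.

Since $|\nabla(\psi-l)|\le\delta$ in $B_\delta(z)$, we have $\psi-l\ge\delta^2/8$ on a fixed fraction of $\pa B_\delta(z)$. By convexity, the outer normal derivative of $\psi-l$ on this sphere is at least $(\psi-l)/\delta\ge0$. The divergence theorem concludes the proof.
\end{proof}

\begin{proposition}\label{prop:key}
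Let $v$ satisfy \eqref{H}. Suppose that, for some $\varrho\ge0$,
\begin{equation}\label{stat}
\Big|\int T(v):DY\Big|\le\varrho\|DY\|_\infty+K\|Y\|_\infty\qquad\text{for all }Y\in C_c^\infty(B_1;\R^n).
\end{equation}
Then, with $\alpha=1/(2n(n-1))$, for all $\delta\in(0,1)$,
\[
\delta^{2-n}(\nu\otimes\nu)\big(\{|x-y|<\delta\}\big)\le C(\varrho+\delta^\alpha).
\]
\end{proposition}

\begin{proof}
Partition $\R^n$ into a grid of cubes $\mathsf c$ of side $\delta$. It suffices to bound $\delta^{2-n}\sum_{\mathsf c}\nu(\mathsf c)^2$. Call a cube \emph{heavy} if $\nu(\mathsf c)\ge\delta^{n-3/2}$. The other cubes contribute at most $C\delta^{1/2}$, and there are $J\le C\delta^{3/2-n}$ heavy cubes. We may assume $J\ge1$.

\smallskip
\emph{Step 1 - The vector field.} For $i=1,\dots,n$, apply Lemma \ref{lem:convex} with $d=n-1$ to the projections along $e_i$ of the centers of the heavy cubes. We obtain convex functions $\psi_i$ on $\R^n$, independent of $x_i$, with Lipschitz constant $L\le C\delta^{1/(2(n-1))}$. Let $\chi_\delta\ge0$ be a mollifier with $\chi_\delta\ge c\delta^{-n}$ on $B_{(2+n)\delta}$, and set $X=\nabla(\chi_\delta*\sum_i\psi_i)$. Then
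\[
0\le DX\le nI,\qquad|X|\le nL,\qquad\int_{B_t}|DX|\le C\int_{B_t}\dv X\le CLt^{n-1}\quad\text{for all }t>0 .
\]
In particular $\|DX\|_{L^n(B_2)}\le CL^{1/n}\le C\delta^\alpha$.

\smallskip
\emph{Step 2 - Upper bound.} By \eqref{zeta},
\[
\Big|\int\big(T(w)-\eta^2T(v)\big):DX\Big|\le C\int(\eta|\nabla v|+|\zeta|)\,|\zeta|\,|DX|\le C\delta^\alpha .
\]
In $B_2$ we used H\"older's inequality with exponents $2$, $\frac{2n}{n-2}$, $n$. Outside $B_2$ we summed over dyadic annuli. Taking $Y=\eta^2X$ in \eqref{stat}, we find $|\int\eta^2T(v):DX|\le C(\varrho+L)$. Therefore $\int T(w):DX\le C(\varrho+\delta^\alpha)$.

\smallskip
\emph{Step 3 - Lower bound.} Let $\mathsf c$ be a heavy cube with center $z$. Put $M_i=\delta^{-n}\int_{B_{2\delta}(z)}D^2\psi_i$ and $M=\sum_iM_i$. Then $M_i\ge0$, $M_ie_i=0$, $\tr M_i\ge c$, and $DX\ge cM$ in $\mathsf c$.

Let $\xi$ be a unit eigenvector for the largest eigenvalue of $M$, and let $\lambda$ be the second largest eigenvalue. Choose $i$ with $|\xi_i|\ge n^{-1/2}$. Every unit vector $y$ can be written as $y'+te_i$, with $y'\perp\xi$ and $|y'|\le1+\sqrt n$. Thus $M_iy\cdot y=M_iy'\cdot y'\le C\lambda$, and so $\lambda\ge c$. Consequently $DX\ge c\Pi$ in $\mathsf c$, for a constant orthogonal projection $\Pi$ of rank two.

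Let $\nu_{\mathsf c}$ be the restriction of $\nu$ to $\mathsf c$, and let $e\in\ker\Pi$ be a unit vector. Using \eqref{sym} for $\nu_{\mathsf c}$ and the field $\Pi x$, we get
\begin{align*}
\iint_{\mathsf c\times\mathsf c}\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^n}\de\nu\de\nu&\ge c\iint_{\mathsf c\times\mathsf c}\frac{|\Pi(x-y)|^2}{|x-y|^n}\de\nu\de\nu\\
&=c'\int_{\R^n}|(I-\Pi)\nabla G*\nu_{\mathsf c}|^2\ge c''\delta^{2-n}\nu(\mathsf c)^2 .
\end{align*}
The last inequality holds because $|\pa_eG*\nu_{\mathsf c}|\ge c\delta^{1-n}\nu(\mathsf c)$ in $B_\delta(z+2n\delta e)$. Since $DX\ge0$, the kernel in \eqref{sym} is non-negative everywhere. We may therefore sum over the heavy cubes and conclude by Step 2.
\end{proof}

\begin{corollary}\label{cor:comp}
Let $v_j$ satisfy \eqref{H} and \eqref{stat}, with constants $K$ and $\varrho_j$. Suppose that either $\varrho_j=0$ for all $j$, or $\mu_j\le A_j\de x$ with $A_j\to\infty$ and $\varrho_j\log A_j\to0$. Then $\{v_j\}$ is precompact in $H^1_\loc(B_1)$.
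\end{corollary}

\begin{proof}
Pass to a subsequence as in Lemma \ref{lem:defect}. In the second case, we sum the estimate of Proposition \ref{prop:key} over the dyadic scales between $A_j^{-1}$ and $\delta$, and use the density bound below $A_j^{-1}$:
\[
\iint_{\{|x-y|<\delta\}}G(x-y)\de\nu_j\de\nu_j\le C\big(\delta^\alpha+\varrho_j\log A_j+A_j^{-1}\big).
\]
In the first case we sum over all scales below $\delta$, and obtain the bound $C\delta^\alpha$. Letting $j\to\infty$ and then $\delta\to0$, we see that the energy of $\nu_j$ converges to that of $\nu$. So $\nabla w_j\to\nabla w$ in $L^2$, and $\eta\nabla v_j$ converges in $L^2$ by \eqref{zeta}. As $\eta$ is arbitrary, the proof is complete.
\end{proof}

We can now justify the description of $\cG_0$ given in the introduction. For Lipschitz configurations the frequency argument below is standard \cite{CL,TT}. Also, $\{U,-U\}$ is a Dir-stationary two-valued map, and the regularity of such maps is the subject of the recent preprint \cite{Dir}. We include a short proof, without claiming the statement as new.

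\begin{lemma}\label{lem:lip}
Let $n\ge2$. Every $U\in\cG_0$ is locally Lipschitz, and harmonic in $\{U>0\}$. The set $\Lambda_n$ is closed, and $\min\Lambda_n=1$.
\end{lemma}

\begin{proof}
By \eqref{G}, identities \eqref{dh} and \eqref{dN} hold for $U$ at every center $x$, with $P=Q=0$. So $h>0$ and $N(x,\cdot)$ is non-decreasing, and it is constant only if $U$ is homogeneous about $x$. By Corollary \ref{cor:comp}, sequences in $\cG_0$ which are bounded in $H^1_\loc$ are precompact there. In particular, by blowing up, $N(x,0^+)\in\Lambda_n\cup\{0\}$.

We claim that there is $\eps=\eps(n)>0$ such that $N(x,r)\le\eps$ implies $N(x,r/2)\le N(x,r)/2$. Otherwise there are counterexamples $U_j$ with $x=0$, $r=1$, $h(1)=1$ and $0<d_j^2:=\int_{B_1}|\nabla U_j|^2\to0$. The means $c_j$ of $U_j$ on $B_1$ have a positive limit. By Corollary \ref{cor:comp}, $f_j=(U_j-c_j)/d_j$ converges in $H^1_\loc(B_1)$ along a subsequence. The limit is harmonic, because $c_j\Delta f_j=d_j(|\nabla f_j|^2-\frac12\Delta f_j^2)\to0$ by \eqref{G}. Thus $\limsup N_j(0,1/2)/N_j(0,1)\le1/4$, a contradiction.

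It follows that $\Lambda_n$ is a closed subset of $[\eps,\infty)$. Consider the closed set $Z=\{x:N(x,0^+)\ge\eps\}$. Off $Z$ we have $N(x,r)\le Cr$ locally uniformly. So $U$ is continuous there by Morrey's lemma, positive by \eqref{dh}, and then harmonic by the second relation in \eqref{G}. For $x\in Z$, subharmonicity gives $\sup_{B_r(x)}U\le Ch(x,2r)\le Cr^{\gamma_0}$ locally uniformly, where $\gamma_0=\min\Lambda_n$. Thus $U$ is continuous and $Z=\{U=0\}$. By the gradient estimate for harmonic functions, it remains to show that $\gamma_0=1$.

Let $V\in\cG_0$ be $\gamma_0$-homogeneous. At each zero $y$, the growth of $V$ gives $N(y,\cdot)\le\gamma_0$, while $N(y,0^+)\ge\gamma_0$. So $V$ is $\gamma_0$-homogeneous about $y$, and hence invariant in the direction $y$. Its zero set is therefore a linear subspace. It is a hyperplane, since otherwise it would be removable, against the maximum principle. Thus $V$ is linear on both sides, and $\gamma_0=1$.
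\end{proof}

\section{Blow-up analysis}\label{sec:blow}

\begin{proof}[Proof of Theorem \ref{thm:blow}, except for the assertion on $n=2$]
By \eqref{energy} and the normalization on $\pa B_1$, the family $v_r$ is bounded in $H^1_\loc$, and its weak limits are non-trivial. They are $\gamma$-homogeneous by \eqref{radial}. If $x_0\notin\cD$, then $\gamma\le\gamma_p$, $a(r)$ is bounded and $b(r)\to0$; moreover $a(r)\to0$ if $\gamma<\gamma_p$. So (i) follows from Remark \ref{rem:ell}.

Let $x_0\in\cD$. By Proposition \ref{prop:hom}, $a(r)\to\infty$ and $a(r)(v_r^+)^p\to0$ in $L^1_\loc(\R^n)$. Hence, along a subsequence of any sequence $r_j\to0$, we have $v_j:=v_{r_j}\weak-U$ with $U\ge0$, and $b(r_j)\to b$, where $b=0$ if $\gamma<\gamma^*$. On every ball, $v_j$ satisfies \eqref{H} with
\[
\mu_j=a(r_j)(v_j^+)^{p-1},\qquad g_j=-b(r_j)(v_j^-)^{q-1}.
\]
Passing to the limit in the equation and in \eqref{var}, we see that
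\begin{equation}\label{pass}
U\text{ satisfies \eqref{G} in every open set where }v_j\to-U\text{ strongly in }H^1_\loc .
\end{equation}

Now choose $r_j$ so that $P(r_j)h(r_j)^{-2}\log a(r_j)\to0$. By \eqref{var},
\[
\int T(v_j):DY=\frac{2a(r_j)}p\int(v_j^+)^p\dv Y-2\int g_j\,Y\cdot\nabla v_j .
\]
So \eqref{stat} holds in $B_1$ with $\varrho_j=CP(r_j)/h(r_j)^2$. By Remark \ref{rem:ell}, $|u|\le r_j^{\gamma_p}$ in $B_{r_j}(x_0)$ for large $j$. This gives $\mu_j\le A_j:=Ca(r_j)^{1/(2-p)}$ in $B_1$. By Corollary \ref{cor:comp}, the convergence is strong in $H^1_\loc(B_1)$. Thus \eqref{G} holds in $B_1$. It holds in $\R^n$ by homogeneity, since either $b=0$ or $\gamma=\gamma_q$. Finally, by \eqref{var} and \eqref{G},
\[
|\nabla v_j|^2\to\tfrac12\Delta(U^2)+bU^q=|\nabla U|^2
\]
as distributions in $\R^n$. So the convergence is strong in $H^1_\loc(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}-(i) and (ii)]
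Part (i) is the boundedness of $b(r)$. The positive integers below $\gamma_p$ belong to $\cO$, and so do $\gamma_p$ and, when finite, $\gamma^*$. By Propositions \ref{prop:known} and \ref{prop:hom}, any other order lies in $(\gamma_p,\gamma^*)$. It then belongs to $\Lambda_n$ by Theorem \ref{thm:blow}-(ii).
\end{proof}

\section{Blow-ups in two dimensions and rectifiability of the singular set}\label{sec:sing}

Let $(\rho,\theta)$ be polar coordinates in the $(x_1,x_2)$-plane. The assumption on the derivatives in the next lemma is void if $n=2$.

\begin{lemma}\label{lem:planar}
Let $v_j=v_{r_j}\weak v$ be a blow-up at a nodal point of order $\gamma$. Suppose that $\pa_iv_j\to0$ in $L^2(A)$ for $i=3,\dots,n$, where $A$ is an open annulus centered at $0$. Then $v=\rho^\gamma\varphi(\theta)$, where $\varphi$ is continuous and piecewise $C^1$, has at least one zero, and satisfies $\varphi^2+(\varphi')^2\ge c>0$. The set $\{\varphi<0\}\subset S^1$ has a finite number $k\ge1$ of components, and $\gamma=\Gamma(k)$.
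\end{lemma}

\begin{proof}
By homogeneity, $v=\rho^\gamma\varphi(\theta)$ with $\varphi\in H^1(S^1)$. We use the following elementary fact. Let $\phi>0$ solve $\phi''+\gamma^2\phi+\lambda\phi^{\ell-1}=0$ on an arc and vanish at its ends, with $\lambda\ge0$ and $1\le\ell<2$. Its maximum $M$ is determined by the constant $(\phi')^2+\gamma^2\phi^2+\frac{2\lambda}\ell\phi^\ell$, and the arc has length
\begin{equation}\label{time}
2\int_0^1\Big(\gamma^2(1-t^2)+\frac{2\lambda}\ell M^{\ell-2}(1-t^\ell)\Big)^{-1/2}\de t\le\frac\pi\gamma ,
\end{equation}
with equality if and only if $\lambda=0$.

\smallskip
\emph{Case 1: $x_0\notin\cD$} (compare \cite[Theorem 1.8]{STo}). Here $\varphi''+\gamma^2\varphi+a(\varphi^+)^{p-1}=0$. So $(\varphi')^2+\gamma^2\varphi^2+\frac{2a}p(\varphi^+)^p$ is a positive constant, and integration over $S^1$ shows that $\varphi$ changes sign. There are $k$ negative arcs of length $\pi/\gamma$, and $k$ positive arcs of the length in \eqref{time}. If $a=0$, then $k=\gamma\le\gamma_p$. If $a>0$, then $\gamma=\gamma_p<k<2\gamma_p$.

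\smallskip
\emph{Case 2: $x_0\in\cD$.} Along a subsequence, $b(r_j)\to b$ and the measure $\cM$ of Lemma \ref{lem:defect} exists. In $A$ we have $\cM e_i=0$ for $i\ge3$, and $\cM x=0$ by \eqref{radial}. So $\cM$ has rank at most one in $A'=A\cap\{\rho>0\}$, and it vanishes there. By \eqref{pass}, $U=\rho^\gamma\phi(\theta)$, with $\phi=-\varphi\ge0$, satisfies \eqref{G} in $A'$.

The second relation in \eqref{G} gives $\phi''+\gamma^2\phi+b\phi^{q-1}=0$ in $\{\phi>0\}$. Thus $\phi$ is strictly concave there, and it must have a zero. We test the third relation with $\chi\pa_\theta$, where $\chi\in C_c^\infty(A')$:
\[
\int\rho^{2\gamma-2}\Big(\gamma^2\phi^2-(\phi')^2-\frac{2b}q\phi^q\Big)\pa_\theta\chi-2\gamma\rho^{2\gamma-1}\phi\phi'\,\pa_\rho\chi\de x=0 .
\]
After integrating by parts in $\rho$ and then in $\theta$, the last term becomes $-2\gamma^2\rho^{2\gamma-2}\phi^2\pa_\theta\chi$. Hence $(\phi')^2+\gamma^2\phi^2+\frac{2b}q\phi^q$ equals a positive constant a.e. It follows that $\{\phi=0\}$ is a null set, and that all components of $\{\phi>0\}$ have the same length, which must be $2\pi/k$ for some $k$. By \eqref{time}, if $b=0$ then $k/2=\gamma\in[\gamma_p,\gamma^*]$, and $\phi=c|\sin(k(\theta-\theta_0)/2)|$. If $b>0$, then $\gamma=\gamma^*<k/2$.
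\end{proof}

For $n=2$, Case 2 gives strong convergence away from the origin, and \eqref{energy} extends it across the origin. Together with \eqref{pass}, this completes the proof of Theorem \ref{thm:blow}.

We turn to rectifiability. Fix $A=B_7\setminus\overline{B_2}$. For $x\in S(u)$, small $r$ and $v=v_{x,r}$, let
\[
e(x,r)=\min_{s\in\R}\int_{B_8\setminus B_1}|z\cdot\nabla v-sv|^2\de z,\qquad\mathcal Q_{x,r}(\xi,s)=\int_A|\xi\cdot\nabla v+sv|^2\de z .
\]
By \eqref{radial}, $\int_0e(x,r)\frac{\de r}r<\infty$. Let $S^d$ be the set of $x\in S(u)$ at which the $(d+1)$-th smallest eigenvalue of the quadratic form $\mathcal Q_{x,r}$ on $\R^{n+1}$ has positive lower limit as $r\to0^+$. The extra variable $s$ allows us to compare points of different orders.

\begin{lemma}\label{lem:strata}
We have $S(u)=S^{n-2}$. If $n\ge3$, every nodal point whose order is not in $\cO$ belongs to $S^{n-3}$.
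\end{lemma}

\begin{proof}
Let $x\in S(u)\setminus S^d$. There are a blow-up $v_j\weak v$ and a $(d+1)$-dimensional space of pairs $(\xi,s)$ with $\xi\cdot\nabla v_j+sv_j\to0$ in $L^2(A)$. The functions $\xi\cdot\nabla v$ and $v\not\equiv0$ are homogeneous of different degrees, so $s=0$.

If $d=n-3$, Lemma \ref{lem:planar} applies after a rotation, and $\cV(u,x)\in\cO$. Nodal points outside $S(u)$ have order $1\in\cO$, so the second assertion follows. If $d=n-2$, the lemma applies as well, and moreover $v$ depends only on $x_1$. Since $\cV\ge2$ on $S(u)$, both $\varphi$ and $\varphi'$ tend to $0$ as $\theta\to\pi/2$. This contradicts $\varphi^2+(\varphi')^2\ge c$.
\end{proof}

For a measure $\nu$ and $1\le d<n$, let
\[
\beta_\nu(x,r)^2=\inf_Lr^{-d-2}\int_{B_r(x)}\dist(y,L)^2\de\nu(y),
\]
the infimum being over affine $d$-planes. We use two known results.
\begin{itemize}
\item[(R1)] \cite[Theorem 3.4]{NV}, see also \cite[Theorem 1.1]{Mi}. There are $\delta_0>0$ and $C_0\ge1$, depending only on $n$, with the following property. Let $B_{r_i}(x_i)\subset B_2$ be disjoint, and let $\nu=\sum r_i^d\delta_{x_i}$. If $\int_{B_t(x)}\int_0^t\beta_\nu(y,r)^2\frac{\de r}r\de\nu(y)\le\delta_0t^d$ whenever $B_t(x)\subset B_2$, then $\nu(B_1)\le C_0$.
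\item[(R2)] \cite{AT}. Let $E$ be a Borel set with $\cH^d(E)<\infty$, and $\nu=\cH^d|_E$. If $\int_0^1\beta_\nu(x,r)^2\frac{\de r}r<\infty$ for $\nu$-a.e.\ $x$, then $E$ is countably $d$-rectifiable.
\end{itemize}

\begin{lemma}\label{lem:rect}
The set $S^0$ is at most countable. For $1\le d\le n-2$, $S^d$ is countably $d$-rectifiable.
\end{lemma}

\begin{proof}
Let $\tau_j>0$, $j\in\N$, be small constants to be chosen in terms of $n$ and $j$. We cover $S^d$ by countably many Borel sets $E\subset S(u)$ of the following kind. For some $j$ and $r_0$, we have $\operatorname{diam}E\le r_0$, and for all $x\in E$ and $r\le10r_0$:
\[
\|v_{x,r}\|_{H^1(B_2)}\le j,\qquad\text{the $(d+1)$-th eigenvalue of }\mathcal Q_{x,r}\text{ is at least }\frac1j,\qquad\int_0^{10r_0}e(x,t)\frac{\de t}t\le\tau_j .
\]
Fix such an $E$. Let $x,y\in E$ with $|x-y|<r\le10r_0$, and put $\xi=(y-x)/r$ and $v=v_{x,r}$. The trace inequality gives $h(y,r)\le Cj\,h(x,r)$. Since $A-\xi\subset B_8\setminus B_1$, there are $s_x,s_y\in\R$ with
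\[
\int_A|z\cdot\nabla v-s_xv|^2\le e(x,r),\qquad\int_A|(z-\xi)\cdot\nabla v-s_yv|^2\le Cj^2e(y,r).
\]
Subtracting, $\mathcal Q_{x,r}(\xi,s_y-s_x)\le C_j(e(x,r)+e(y,r))$. We project to $\R^n$ the span of the first $d$ eigenvectors of $\mathcal Q_{x,r}$. This gives a $d$-plane $L_{x,r}$ through $x$, independent of $y$, such that
\begin{equation}\label{flat}
\dist(y,L_{x,r})^2\le C_jr^2\big(e(x,r)+e(y,r)\big).
\end{equation}
If $d=0$ and $x\ne y$, we divide by $r^3$ and integrate over $|x-y|<r<2|x-y|$, obtaining $1\le C_j\tau_j$. So, for small $\tau_j$, $E$ has at most one point.

Let $d\ge1$. Let $\nu$ be a measure on $E$, and $0\le s<t\le10r_0$. Suppose that $\nu(B_r(x))\le C_1r^d$ for all $x$ and all $s<r\le2t$. Then \eqref{flat} and Fubini's theorem give
\begin{equation}\label{carl}
\int_{B_t(x)}\int_s^t\beta_\nu(y,r)^2\frac{\de r}r\de\nu(y)\le2C_jC_1\int_{B_{2t}(x)}\int_0^te(y,r)\frac{\de r}r\de\nu(y)\le2^{d+1}C_jC_1^2\tau_jt^d .
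\end{equation}
Take disjoint balls $B_s(x_i)$ with $x_i\in E$ and $0<s\le r_0$, and let $\nu=s^d\sum\delta_{x_i}$. Note that $\beta_\nu(\cdot,r)=0$ for $r\le s$. Following \cite{NV}, we show by induction on $l$ that $\nu(B_T(x))\le C_0T^d$ for all $x$ and all $T=2^ls\le4r_0$. This is clear for $l=0$. If it holds up to $T/2$, then by covering $\nu(B_r(x))\le C_1(n)r^d$ for $s\le r\le4T$. So \eqref{carl} holds for $t\le2T$. For small $\tau_j$, we can apply (R1), rescaled, to the balls centered in $B_T(x)$, and this closes the induction.

Using maximal families of balls and letting $s\to0$, we obtain $\cH^d(E\cap B_r(x))\le Cr^d$ for all $x$ and $r$. Now \eqref{carl} applies to $\nu=\cH^d|_E$ with $s=0$, and (R2) concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}-(iii)]
Use Lemma \ref{lem:planar} if $n=2$, and Lemmas \ref{lem:strata} and \ref{lem:rect} if $n\ge3$.
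\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Rectifiability follows from Lemmas \ref{lem:strata} and \ref{lem:rect}. Let $n=2$, and let $x_j\in S(u)\setminus\{x_0\}$ converge to $x_0\in\Omega$. Put $r_j=|x_j-x_0|$. Along a subsequence, $(x_j-x_0)/r_j\to y\in\pa B_1$ and $v_{x_0,r_j}\weak v$. If $x_0\notin\cD$, the convergence is in $C^1_\loc$, so $v(y)=|\nabla v(y)|=0$. This contradicts Lemma \ref{lem:planar}.

It remains to exclude that all $x_j$ belong to $\cD$. In that case, for $0<t\le1$,
\[
h(x_j,tr_j)\le Ct^{\gamma_p}h(x_0,r_j).
\]
Indeed, $h(x_j,r_j)\le Ch(x_0,r_j)$ by the trace inequality. If $\lambda_-=0$, the function $r^{-\gamma_p}h(x_j,r)$ is non-decreasing. If $\lambda_->0$, we use \eqref{dec} at $x_j$ with $\ell=q$ and $\beta=\gamma_p$, together with $r_j^{\gamma_q}\le Ch(x_0,r_j)$. In the limit, $v$ vanishes at $y$ with order at least $\gamma_p\ge2$, again contradicting Lemma \ref{lem:planar}.
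\end{proof}

\begin{remark}
The rectifiability proof also works for $p=q$ and $\lambda_\pm>0$, where the question was left open in \cite[Section 1.1]{STe}. In that case Proposition \ref{prop:known} holds by \cite{STe}, and the first part of the proof of Lemma \ref{lem:neg} gives $W_{\gamma_p}(0^+)<0$. So only Cases 1 and 3 occur in Proposition \ref{prop:hom}, the latter with $\ell=p$ and $\omega=-W_{\gamma_p}$. They give (a)--(c) and the boundedness of $a$ and $b$. Blow-ups are then $C^1$ solutions. By conservation of the Hamiltonian, those at singular points cannot depend on one variable only. Hence $S(u)=S^{n-2}$, and Lemma \ref{lem:rect} applies.
\end{remark}

\section{Construction of solutions with prescribed vanishing order}\label{sec:ex}

We use the fixed point scheme of \cite{AW} and \cite[Section 6]{STo}. To identify the order, we run it in a cone of functions which are monotone in the angle.

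\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $\mathcal C\subset C(\overline{B_1})$ be the closed convex cone of functions which are even and $2\pi/k$-periodic in $\theta$, and non-increasing in $\theta\in[0,\pi/k]$. Let $f$ be the nonlinearity in \eqref{eq}. If $p=1$, we first replace $\chi_{\{s>0\}}$ by $\min\{s^+/\eps,1\}$. Then $f$ is continuous and non-decreasing, and $|f(s)|\le C(1+|s|^{q-1})$. For $v\in\mathcal C$, let $w$ solve
\[
-\Delta w=f(v)\ \text{ in }B_1,\qquad w=\cos k\theta\ \text{ on }\pa B_1,
\]
and put $\mathcal Tv=w-w(0)$. Then $\|\mathcal Tv\|_{W^{2,3}(B_1)}\le C(1+\|v\|_\infty^{q-1})$.

The function $w\in C^1(\overline{B_1})$ has the symmetries of $v$. In the sector $\{0<\theta<\pi/k\}$ we have $\Delta\pa_\theta w=-\pa_\theta f(v)\ge0$ as distributions. Moreover $\pa_\theta w$ vanishes on the two radii, and it is non-positive on the arc. So $\pa_\theta w\le0$ in the sector, and $\mathcal Tv\in\mathcal C$.

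Since $q<2$, the continuous compact map $\mathcal T$ preserves $\mathcal C\cap\{\|v\|_\infty\le M\}$ for a large $M$ independent of $\eps$. By Schauder's theorem it has a fixed point. If $p=1$, we let $\eps\to0$ and argue as in Remark \ref{rem:ell}. We obtain a solution $u\in\mathcal C$ of \eqref{eq} with $u(0)=0$. It is non-trivial, as it is not constant on $\pa B_1$.

Let $\rho^\gamma\varphi(\theta)$ be a blow-up of $u$ at $0$. Then $\varphi$ is even, $2\pi/k$-periodic and non-increasing on $[0,\pi/k]$. By Lemma \ref{lem:planar} it has a zero and takes negative values, so $\varphi(0)\ge0>\varphi(\pi/k)$. Hence $\{\varphi<0\}$ has exactly $k$ components, and the same lemma gives $\cV(u,0)=\Gamma(k)$.
\end{proof}

\end{document}
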